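\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The spectrum of random matrices with independent entries\\ and no moment assumptions}
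\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the whole spectrum of a Hermitian random matrix with independent, symmetrically distributed entries. With high probability, every eigenvalue is within $o(1)$ of the spectrum of the lift of the matrix to the universal covering tree. The converse holds when the large entries form no cycle. The entries may be matrix valued, sparse and differently distributed, and they need not have any moment. For centered entries with slightly more than two moments, symmetry is not needed. As consequences, we identify the asymptotic norm of polynomials in such matrices, and we decide which spectral gaps of a matrix with a variance profile survive when the fourth moment is infinite. The answer depends on the signs of the solution of the Dyson equation.
\end{abstract}

\section{Introduction}

The extreme eigenvalues of large random matrices have been studied for more than forty years. F\"uredi and Koml\'os \cite{FK} proved that the norm of a Wigner matrix with bounded entries converges to the edge of the semicircle law, and Bai and Yin \cite{BY88} showed that the fourth moment decides the matter. When the variances depend on the position of the entry, the limiting spectral distribution is described by a Dyson equation \cite{AEK,Zhu}. Eigenvalues away from the corresponding spectrum were excluded in \cite{AEKN} for entries with all moments finite. Cheliotis and Louvaris \cite{CL} obtained the limit of the norm under a fourth moment assumption, for step, continuous, band and other profiles.

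The norm is one case of a wider question: which parts of the real line contain eigenvalues? Other cases concern the smallest singular value \cite{BY93}, the interior gaps \cite{BS}, and, through matrix valued entries, the norms of polynomials in several matrices \cite{HT,And}. The most general answer is due to Bandeira, Boedihardjo, Brailovskaya and van Handel \cite{BBH,BH}. If all entries are smaller than a negative power of $\log N$, the spectrum is close to that of a deterministic operator built from the variance profile. Without smallness, the profile no longer determines the spectrum. Large entries \cite{ABP} and large rows \cite{ADK,TY} create outliers at the top. On the other hand, Tikhomirov \cite{Tik} proved that the limit of the smallest singular value of a rectangular i.i.d.\ matrix requires only two moments. These results have separate proofs, and we know of no earlier description of the whole spectrum that covers heavy tails, sparsity and inhomogeneity together.

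In this paper we give such a description. The operator that replaces the variance profile is the lift of the matrix to the universal covering tree. Theorems of this form are known for graphs of bounded degree. They are due to Friedman \cite{Fr} and to Bordenave and Collins \cite{BC} for random regular graphs and lifts. Closest to our work are the results on random signings of Mohanty, O'Donnell and Paredes \cite{MOP} and of O'Donnell and Wu \cite{OW}. In all of these the cover is a fixed periodic tree. Here it is a random inhomogeneous tree of degree $N-1$, with weights of every size.

The works on bounded degree graphs count long non-backtracking walks. We argue differently. We replace the signs of the entries, one at a time, by generators of a free group. In a gap of the cover, the effect of one replacement cancels to first order. What remains is an analytic function, which contributes nothing, plus a small multiple of the spectral mass in the gap. Hence the expected number of eigenvalues in an interval is at most a small multiple of the expected number in a slightly larger interval, and iteration shows that there are none. Interpolation towards a free model was used in \cite{CGP,BBH}, and comparison with Green functions of trees is central in \cite{HY}. Our condition on subgraphs with two cycles is a weighted form of the bicycle-free condition of \cite{MOP}, which goes back to the tangles of \cite{Fr}.

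\smallskip
\noindent\textbf{Notation}. We write $\|\cdot\|$ for the operator norm and $\spec$ for the spectrum. For $U,V\subset\R$, the relation $U\subset_t V$ means that every point of $U$ is within distance $t$ of $V$. The letters $c,C$ denote positive constants independent of $N$, and
\[\gamma:=(\log N)^{-1/3}.\]
A quantity is \emph{negligible} if it is $O(N^{-K})$ for every $K$. An event is negligible if its probability is.

\section{Statement of the results}

Fix $k\ge1$. Throughout, $X=(X_{ij})_{i,j\in[N]}$ has entries in $M_k(\C)$ and $X_{ji}=X_{ij}^*$. We regard the off-diagonal entries as weights on the edges of the complete graph $K_N$. Let $\pi$ be the covering map from the $(N-1)$-regular tree onto $K_N$. The \emph{lift} $\hX$ is the operator on square summable $\C^k$-valued functions on this tree with blocks
\[\hX_{pq}=X_{\pi(p)\pi(q)}\quad\text{if $p,q$ are equal or adjacent},\qquad \hX_{pq}=0\quad\text{otherwise}.\]
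Changing the signs of off-diagonal entries does not change $\spec\hX$. We also set
\[\rho(X):=\max_{\mathcal C\text{ cycle of }K_N}\ \min_{e\in \mathcal C}\|X_e\|.\]

\begin{assumption}\label{A:main}
The entries $(X_{ij})_{i\le j}$ are independent, and the off-diagonal ones satisfy one of the following.
\begin{itemize}
\item[(a)] $X_{ij}$ and $-X_{ij}$ have the same law, and there are constants $b>0$, $\delta\in(0,1/2]$ such that the numbers $p_{ij}:=\E\min\{\|X_{ij}\|^2/b^2,1\}$ satisfy
\begin{equation}\label{pij}
\max_i\sum_{j\ne i}p_{ij}\le\frac18,\qquad \max_{i\ne j}p_{ij}\le N^{-1/2-\delta}.
\end{equation}
\item[(b)] $\E X_{ij}=0$ and $\E\{\|X_{ij}\|^2\log^7(2+\sqrt N\|X_{ij}\|)\}\le C/N$.
\end{itemize}
\end{assumption}

The diagonal is arbitrary. The first inequality in \eqref{pij} is a normalization: it holds for some $b$ whenever the sums $\sum_{j\ne i}\|X_{ij}\|^2$ are tight, uniformly in $i$ and $N$. Some condition like the second is needed. Indeed, a direct sum of many randomly signed copies of $K_4$ has norm $3$ with high probability, while its lift has norm $2\sqrt2$. Our main result is the following.

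\begin{thm}\label{T:main}
Under Assumption \ref{A:main} there is a constant $C$ such that, with probability tending to one,
\begin{equation}\label{main}
\spec X\subset_{C\gamma}\spec\hX\qquad\text{and}\qquad\spec\hX\subset_{C\gamma+2\rho(X)}\spec X.
\end{equation}
In particular, the Hausdorff distance between $\spec X$ and $\spec\hX$ tends to zero in probability if
\begin{equation}\label{nocyc}
\max_{i\ne j}\PP(\|X_{ij}\|>t)=o(1/N)\quad\text{for every }t>0.
\end{equation}
\end{thm}

The errors in \eqref{main} are absolute, even when $\|X\|$ diverges. We do not claim that the rate $\gamma$ or the exponent $1/2$ in \eqref{pij} is optimal. Since $k$ is arbitrary, the theorem implies a strong convergence statement.

\begin{cor}\label{C:poly}
Let $X^{(1)},\dots,X^{(q)}$ be Hermitian $N\times N$ random matrices whose norms are tight. Suppose that the matrix with entries $\diag(X^{(1)}_{ij},\dots,X^{(q)}_{ij})$ satisfies Assumption \ref{A:main} and \eqref{nocyc}. Then for every noncommutative polynomial $P$,
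\[\|P(X^{(1)},\dots,X^{(q)})\|-\|P(\hX^{(1)},\dots,\hX^{(q)})\|\to0\quad\text{in probability}.\]
\end{cor}

Theorem \ref{T:main} comes from a result in which only the signs are random. Put $w_e:=\min\{\|X_e\|^2,1\}$, and call $w(F):=\prod_{e\in F}w_e$ the \emph{weight} of a subgraph $F$. A \emph{bicycle} is a connected graph without leaves that has one more edge than it has vertices.

\begin{defn}\label{D:adm}
Let $\delta\in(0,1]$. A deterministic matrix $X$ is \emph{$\delta$-admissible} if
\begin{itemize}
\item[(a)] $\sum_{j\ne i}w_{ij}\le\log N$ for every $i$;
\item[(b)] every connected subgraph with more than $\log^2N$ vertices has weight less than $1/N$;
\item[(c)] the bicycles that contain any given vertex have total weight at most $N^{-\delta}$.
\end{itemize}
\end{defn}

Let $X^\e$ be obtained by multiplying the entries on the edges $e$ by independent uniform signs $\e_e$.

\begin{thm}\label{T:sign}
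If $X$ is $\delta$-admissible, then outside a negligible event, uniformly in $X$,
\[\spec X^\e\subset_\gamma\spec\hX\qquad\text{and}\qquad\spec\hX\subset_{\gamma+2\rho(X)}\spec X^\e.\]
\end{thm}

The term $\rho(X)$ cannot be omitted: a triangle has three eigenvalues, and its lift has spectrum $[-2,2]$.

We turn to matrices with a variance profile and ask when the profile still predicts the spectrum.

\begin{assumption}\label{A:prof}
We have $k=1$ and $X=\diag(\alpha_1,\dots,\alpha_N)+W$, where the $\alpha_i$ are deterministic and uniformly bounded. The matrix $W$ has zero diagonal and independent centered entries above it, and the variables $N|W_{ij}|^2$ are uniformly integrable. The entries are symmetric in law, or they satisfy Assumption \ref{A:main}(b).
\end{assumption}

This implies Assumption \ref{A:main} and \eqref{nocyc}. Put $s_{ij}:=\E|W_{ij}|^2\le C/N$. The Dyson equation
\begin{equation}\label{dyson}
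1/m_i(z)=z-\alpha_i-\sum_js_{ij}m_j(z)
\end{equation}
has a unique solution of the form $m_i(z)=\int(z-x)^{-1}d\mu_i(x)$ with probability measures $\mu_i$ \cite{AEK}. Let $\Sigma_N:=\bigcup_i\supp\mu_i$.

\begin{defn}\label{D:reg}
A real number $\lambda$ is \emph{regular} if there are $c>0$ and, for each large $N$, real numbers $m_i,p_i$ with $|m_i|,p_i\in[c,1/c]$ such that, uniformly in $i$,
\begin{equation}\label{reg}
1/m_i=\lambda-\alpha_i-\sum_js_{ij}m_j+o(1),\qquad m_i^2\sum_js_{ij}p_j\le p_i-c.
\end{equation}
A pair $\{i,j\}$ is then called \emph{resonant} if $m_im_j>0$.
\end{defn}

Every $\lambda$ with $\liminf_N\dist(\lambda,\Sigma_N)>0$ is regular. To see this, take $m_i=m_i(\lambda)$ and $p_i=-m_i'(\lambda)$, and differentiate \eqref{dyson}.

\begin{thm}\label{T:gap}
Suppose that Assumption \ref{A:prof} holds.
\begin{itemize}
\item[(i)] Let $\lambda$ be regular. Assume that $\PP(\sqrt N|W_{ij}|>t)\le Ct^{-4}$ for all $t>0$ and all resonant pairs, and that
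\[\sum_{\{i,j\}\text{ resonant}}\PP(|W_{ij}|>t)\to0\quad\text{for every }t>0.\]
Then there is $c'>0$ such that $\PP(\dist(\lambda,\spec X)\ge c')\to1$.
\item[(ii)] Let $\liminf_N\dist(\lambda,\Sigma_N)>0$, and assume that
\[\sum_{i<j}\PP\big(\big||W_{ij}|^2m_i(\lambda)m_j(\lambda)-1\big|<t\big)\to\infty\quad\text{for every }t>0.\]
Then $\dist(\lambda,\spec X)\to0$ in probability.
\end{itemize}
\end{thm}

\begin{rem}
1) Above $\Sigma_N$ all $m_i$ are positive. Every pair is resonant, and (i) asks for a condition of Bai--Yin type, as in \cite{CL}. Below the spectrum of a Gram matrix no non-zero entry is resonant, so no such condition is needed. This is the phenomenon of \cite{Tik}; see Section \ref{S:ex}.

2) Suppose that $W_{ij}=\sqrt{s_{ij}}\,\xi_{ij}$ with i.i.d.\ $\xi_{ij}$ such that $\PP(|\xi_{ij}|>t)\sim ct^{-\alpha}$, where $2<\alpha<4$. Consider an open interval that is disjoint from $\Sigma_N$ for all large $N$. The signs of the $m_i$ are constant on it. If no resonant pair has $s_{ij}>0$, its compact subsets contain no eigenvalue with high probability. If $cN^2$ resonant pairs have $s_{ij}\ge c/N$, each of its points is a limit of eigenvalues.
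\end{rem}

\section{Analysis of the resolvent}\label{S:res}

In Sections \ref{S:res}--\ref{S:sign} and \ref{S:tech}, the matrix $X$ is deterministic and $\delta$-admissible, and $N$ is large. We put
\[a_e:=\|X_e\|,\qquad\sigma:=(\log N)^{1/2},\qquad r:=\lceil(\log N)^{9/10}\rceil,\qquad\eta:=(\log N)^{-3}.\]
The symbols $\Pi$ and $\Lambda$ stand for quantities bounded by $(\log N)^C$ and $(\log N)^{Cr}$ respectively. They may change from line to line. Note that $\Lambda=N^{o(1)}$.

\subsection{Freezing large entries and heavy cycles}

Let $\kappa:=N^{-\delta/4}$, and call a cycle \emph{heavy} if its weight is at least $\kappa$. An edge is \emph{frozen} if $a_e>1$ or if it lies on a heavy cycle. The other edges are \emph{active} and form the set $E$. They satisfy $w_e=a_e^2\le1$. The connected components of the graph of frozen edges, single vertices included, are the \emph{clusters}. We write $[x]$ for the cluster of $x$.

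\begin{lem}\label{L:cl}
Every cluster has weight at least $\kappa$, at most $\log^2N$ vertices, and at most one cycle.
\end{lem}

\begin{proof}
Suppose that a cluster contains two heavy cycles, and choose two at minimal distance in it. A shortest path between them has no edge on a heavy cycle, so it has weight $1$. The union of the cycles and the path contains a bicycle of weight at least $\kappa^2>N^{-\delta}$, which is impossible. Thus a cluster has at most one heavy cycle, and its weight is at least $\kappa$. Now apply (b) and (c) of Definition \ref{D:adm}.
\end{proof}

A cluster with a cycle is \emph{marked}. Unmarked clusters have weight $1$. Contracting the clusters gives a multigraph $\cG$ with edge set $E$, in which loops and pairs of parallel edges count as cycles. The edges at any cluster have total weight at most $\log^3N$.

A connected subgraph of $\cG$, possibly a single cluster, is \emph{short} if it has at most $C_0r$ edges. The estimates below hold for any fixed $C_0$. Adding edges one at a time, we see that for every short $F_0$,
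\begin{equation}\label{grow}
\sum_{F\supset F_0,\ F\text{ short}}w(F)\le\Lambda\,w(F_0).
\end{equation}
This has the following consequence.
\begin{itemize}
\item[($*$)] Suppose that, in a family of short graphs, the members through any given cluster have total weight at most $b$. Then the short graphs that contain a given cluster $v$ and some member of the family have total weight at most $\Lambda b$.
\end{itemize}
Indeed, sum first over the graph, then over the member, and last over a shortest path from $v$ to the member.

The \emph{rank} of a connected subgraph of $\cG$ is its cycle rank plus the number of its marked clusters.

\begin{lem}\label{L:rank}
For every cluster $v$:
\begin{itemize}
\item[(i)] the short graphs through $v$ of rank at least $2$ have total weight at most $N^{-\delta/3}$;
\item[(ii)] the short graphs through $v$ that contain a cycle have total weight at most $N^{-\delta/8}$.
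\end{itemize}
\end{lem}

\begin{proof}
(i) Let $F_0$ be a minimal connected graph of rank at least $2$. Deleting a leaf or an edge of a cycle lowers the rank by at most one. So $F_0$ has rank $2$ and its leaves are marked. Expand its clusters and remove leaves repeatedly. The result is a bicycle of $K_N$ whose active edges are exactly those of $F_0$, and whose weight is at least $\kappa^2w(F_0)$. Hence the graphs $F_0$ through a given cluster have total weight at most $\kappa^{-2}N^{-\delta}\log^2N$. Apply ($*$).

(ii) A short cycle of $\cG$ has weight at most $\kappa$. If it meets a marked cluster, this follows from (i). Otherwise it expands to a cycle of $K_N$ of the same weight, which has an active edge and so is not heavy. Let $h$ be the total weight of the short cycles through a given cluster. Two distinct ones satisfy $w(\mathcal C)w(\mathcal C')\le w(\mathcal C\cup\mathcal C')$. Their union has rank at least $2$ and arises from at most $\Lambda$ pairs. Thus $h^2\le\kappa h+\Lambda N^{-\delta/3}$, which gives $h\le N^{-\delta/7}$. Apply ($*$).
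\end{proof}

\subsection{Partial lifts}

From now on we condition on the signs of the frozen edges. Let $A$ consist of the diagonal and frozen entries of $X^\e$. No bound on $\|A\|$ will be used.

Let $\F$ be the free group on $(u_e)_{e\in E}$, acting on $\ell^2(\F)$, and let $\tau$ be the canonical trace of its von Neumann algebra. On matrices over this algebra, $\Tr$ denotes the unnormalized matrix trace tensored with $\tau$, and $\|\cdot\|_1,\|\cdot\|_2$ are the associated norms. For $e=\{x,y\}$ with $x<y$ and a unitary $v$, let $V_e(v)$ have blocks $X_{xy}\otimes v$ at $(x,y)$ and $X_{yx}\otimes v^{-1}$ at $(y,x)$, and zero blocks elsewhere. For $S\subset E$, put
\[H_S:=A\otimes1+\sum_{e\in S}V_e(u_e)+\sum_{e\in E\setminus S}V_e(\e_e),\qquad G_S(z):=(z-H_S)^{-1}.\]
Then $H_\emptyset=X^\e\otimes1$. We write $T:=H_E$ and $\Gamma(z):=(z-T)^{-1}$. These two are deterministic.

Let $\cT$ be the universal covering tree of $\cG$. Its \emph{nodes} are copies of clusters, and we call the vertices inside them \emph{sites}. The operator $T$ is a direct sum of copies of an operator on the sites of $\cT$, which we also denote by $T$. It acts by $A$ inside the nodes and by $X_e$ along the edges. Let $\iota_p$ be the embedding of $\C^k$ at the site $p$.

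Root $\cT$ at any node. Since every node has at most one parent, the parent-to-child part of $T$ along any set $D$ of edges has norm at most
\begin{equation}\label{hop}
\max_p\Big(\sum_{e\in D\text{ from the site $p$ to a child}}a_e^2\Big)^{1/2}\le\sigma.
\end{equation}
In particular $\spec T\subset_{2\sigma}\spec A$. Trivially, $\spec X^\e\subset_N\spec A$.

A walk $\omega$ in $\cG$ spells a word in the $u_e^{\pm1}$, which we also call $\omega$. Let $a(\omega)$ be the product of the $a_e$ over its steps, and let $\supp\omega$ be the subgraph that it visits. Expand $\Gamma(z)=\sum_{g\in\F}\Gamma_g(z)\otimes g$. The block $(\Gamma_g)_{xy}$ vanishes unless $g$ is a non-backtracking walk from $[x]$ to $[y]$. In that case it is the Green function on $\cT$ between the sites over $x$ and $y$ at the ends of a lift of $g$. With $d(z):=\min\{1,\dist(z,\spec T)\}$, we have
\begin{equation}\label{green}
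\|(\Gamma_g)_{xy}\|\le|\im z|^{-|g|-1}a(g),\qquad\sum_{|g|=j}\sum_x\|(\Gamma_g)_{xy}\|^2\le\frac C{d(z)^2}\,e^{-jd(z)/(4\sigma)}.
\end{equation}
The first bound follows by cutting the edges of the lifted walk one after the other and using the resolvent identity. The second is the argument of Combes and Thomas \cite{CT}. Root $\cT$ at a node over $[y]$, and conjugate $T$ by $\exp(\theta\min\{\text{depth},j\})$ with $\theta=d(z)/(8\sigma)$. By \eqref{hop}, this changes $T$ by at most $2\sigma(e^\theta-1)\le d(z)/2$. So the conjugated resolvent has norm at most $2/d(z)$.

\subsection{Local approximation}

Fix $S\subset E$. Let $\phi$ be the $*$-homomorphism of the group algebra $\C[\F]$ that fixes $u_e$ for $e\in S$ and sends $u_e$ to $\e_e$ for $e\notin S$. Applied entrywise, it sends $T$ to $H_S$.

\begin{lem}\label{L:words}
Let $\mathcal W$ be a set of walks of length $O(r)$ from a common cluster. Let $B=\sum_{\omega\in\mathcal W}B_\omega\otimes\phi(\omega)$, where the $B_\omega\in M_k(\C)$ are deterministic and $\|B_\omega\|\le\Lambda a(\omega)$. Outside a negligible event,
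\[\|B\|^2\le\Lambda\sum_{\omega\in\mathcal W}w(\supp\omega).\]
\end{lem}

\begin{proof}
The number $\E\tau(\phi(\omega)^*\phi(\omega'))$ vanishes unless the two walks together use every edge an even number of times. In that case $a(\omega)a(\omega')\le w(\supp\omega\cup\supp\omega')$. A short graph carries at most $\Lambda$ walks of length $O(r)$. So \eqref{grow} gives $\E\|B\|_2^2\le\Lambda\sum_\omega w(\supp\omega)$.

Let $L=O(r)$ be the maximal length. Haagerup's inequality \cite{Haa} says that a combination of words of length $j$ has operator norm at most $j+1$ times its $\ell^2$ norm. Hence $\|B\|\le k(L+1)^{3/2}\|B\|_2$. Since $B$ has degree at most $L$ in the signs, Bonami's inequality \cite{Bon} gives $(\E\|B\|_2^p)^{1/p}\le p^{L/2}(\E\|B\|_2^2)^{1/2}$ for $p\ge2$. Take $p=\log^2N$ and apply Markov's inequality.
\end{proof}

Let $\mathcal D:=\{z:\dist(\re z,\spec A)\le2N,\ \eta\le|\im z|\le1\}$.

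\begin{prop}\label{P:loc}
There are deterministic $b_e\ge0$ with $\sum_{e\ni x}a_e^2b_e^2\le N^{-\delta/10}$ for every $x\in[N]$, such that the following holds for each $S$ outside a negligible event. For all $z\in\mathcal D$, all $x\in[N]$ and all $e=\{x,y\}\in E\setminus S$,
\[\|G_S(z)_{xx}-(\Gamma_1)_{xx}\|\le\beta(z),\qquad\|G_S(z)_{xy}-\e_e(\Gamma_u)_{xy}\|\le\beta(z)+b_e.\]
Here $u=u_e^{\pm1}$ is the step from $x$ to $y$, and $\beta(z):=\Pi e^{-rd(z)/(8\sigma)}+N^{-\delta/50}$.
\end{prop}

\begin{proof}
The resolvents are $\eta^{-2}$-Lipschitz on $\mathcal D$, which has a $1/N$-net of polynomial size. So it suffices to treat one $z$. Put
\[Q:=\sum_{|g|\le r}\Gamma_g\otimes g,\qquad R:=1-(z-T)Q=\sum_gR_g\otimes g.\]
Applying $\phi$ gives $(z-H_S)\phi(Q)=1-\phi(R)$, that is, $G_S=\phi(Q)+G_S\phi(R)$. Therefore
\begin{equation}\label{param}
\|(G_S-\phi(Q))_{xy}\|\le\eta^{-1}\|\phi((R^*R)_{yy})\|^{1/2}\qquad(x,y\in[N]).
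\end{equation}
On $\cT$, a column of $R$ is, up to sign, the commutator of $T$ with the indicator of a ball of radius $r$, applied to the same column of $\Gamma$. By \eqref{hop} and \eqref{green}, $R_g=0$ unless $|g|\in\{r,r+1\}$, and
\[\|(R_g)_{xy}\|\le\Lambda a(g),\qquad\sum_{g,x}\|(R_g)_{xy}\|^2\le\Pi e^{-rd(z)/(4\sigma)}.\]
Now $(R^*R)_{yy}=\sum_{x,g,h}((R_g)_{xy})^*(R_h)_{xy}\otimes g^{-1}h$. The last estimate bounds the terms with $g=h$. Two distinct non-backtracking walks with the same ends contain a cycle in their union. So, by Lemmas \ref{L:words} and \ref{L:rank}(ii), the image under $\phi$ of the other terms has norm at most $\Lambda N^{-\delta/16}$. Thus \eqref{param} is at most $\Pi e^{-rd(z)/(8\sigma)}+\Lambda N^{-\delta/32}$.

Next, $\phi(Q)_{xx}-(\Gamma_1)_{xx}$ is a sum over non-empty closed non-backtracking walks. The same two lemmas bound it by $\Lambda N^{-\delta/16}$.

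Finally, $\phi(Q)_{xy}-\e_e(\Gamma_u)_{xy}$ is a sum over the non-backtracking walks $\omega\ne u$ of length at most $r$ from $[x]$ to $[y]$. Lemma \ref{L:words} bounds it by $b_e:=(\Lambda\sum_\omega w(\supp\omega))^{1/2}$. For each such $\omega$, the graph $\supp\omega\cup\{e\}$ contains a cycle and has weight at least $a_e^2w(\supp\omega)$. It arises from at most $\Lambda$ pairs $(e,\omega)$. Hence $\sum_{e\ni x}a_e^2b_e^2\le\Lambda N^{-\delta/8}$.
\end{proof}

\section{Replacing signs by generators}\label{S:swap}

Define
\[f_t(x):=e^{-(x-t)^2/\eta^2},\qquad J:=\{t\in\R:\dist(t,\spec T)\ge\gamma/4,\ \dist(t,\spec A)\le N+1\}.\]
Within distance $3\eta\log N$ of $J$ we have $d(z)\ge\gamma/5$. Since $r\gamma/\sigma\ge(\log N)^{1/15}$, there we also have
\[\beta(z)\le\beta:=\exp(-(\log N)^{1/20}).\]
Put $\beta_e:=\beta+b_e$. By Proposition \ref{P:loc} and the Cauchy--Schwarz inequality,
\begin{equation}\label{betae}
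a_e\beta_e\le2\beta,\qquad\sum_{e\ni x}a_e^2\beta_e\le\Pi\beta.
\end{equation}
The next lemma is the main step of the paper. Its error term is proportional to the spectral mass near $t$.

\begin{lem}\label{L:swap}
Let $t\in J$, $S\subset E$ and $e=\{x,y\}\in E\setminus S$. Up to a negligible term,
\[\big|\E\Tr f_t(H_{S\cup\{e\}})-\E\Tr f_t(H_S)\big|\le\Pi a_e^2\beta_e\int_{|t'-t|\le\eta\log N}\E\Tr\big(f_{t'}(H_S)_{xx}+f_{t'}(H_S)_{yy}\big)\,dt'.\]
\end{lem}

\begin{proof}
The traces are at most $Nk$, so we may work on the event of Proposition \ref{P:loc}. Assume $x<y$. Write $H=H_S$ and $G=G_S$, and let $B|_e$ be the compression of $B$ to the indices $x,y$. For $v\in\{1,-1,u_e\}$, put
\[W_v:=V_e(v)-V_e(\e_e),\qquad H^v:=H+W_v,\qquad G^v(z):=(z-H^v)^{-1}.\]
We identify $V_e(v)$ and $W_v$ with their compressions. The difference in the statement is the expectation of
\begin{equation}\label{diff}
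\Tr f_t(H^{u_e})-\tfrac12\Tr f_t(H^{1})-\tfrac12\Tr f_t(H^{-1}).
\end{equation}

\textsc{Step 1. The value on the tree.} Define
\[\Gamma^v:=\begin{pmatrix}(\Gamma_1)_{xx}&(\Gamma_{u_e})_{xy}\,v\\(\Gamma_{u_e^{-1}})_{yx}\,v^{-1}&(\Gamma_1)_{yy}\end{pmatrix},\qquad\Delta:=G|_e-\Gamma^{\e_e},\qquad K_v:=W_v+W_v\Gamma^vW_v.\]
The matrix $\Gamma^1$ is the compression of the resolvent on $\cT$ to the two ends of a lift of $e$. Removing that edge disconnects $\cT$. Hence, for $z\notin\R$, we have $(\Gamma^1)^{-1}=\Omega-V_e(1)$ with a block diagonal $\Omega(z)\in M_{2k}(\C)$. Conjugation by $\diag(v,1)$ gives $(\Gamma^v)^{-1}=\Omega-V_e(v)$. Thus $1-W_v\Gamma^{\e_e}=(\Gamma^v)^{-1}\Gamma^{\e_e}$, with inverse $1+W_v\Gamma^v$, and
\begin{equation}\label{fact}
1-W_vG|_e=(\Gamma^v)^{-1}\Gamma^{\e_e}(1-K_v\Delta).
\end{equation}
Let $\mathcal R:=\{z:|\re z-t|\le\eta\log N,\ |\im z|\le\eta\}$. The function $K_v$ is analytic near $\mathcal R$, and $\|K_v\|\le Ca_e/\gamma$ on $\mathcal R$. Also, $\|\Delta(z)\|\le C\beta_e$ when $|\im z|\in\{\eta,2\eta\}$ and $|\re z-t|\le2\eta\log N$.

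\textsc{Step 2. A trace formula.} For an invertible analytic function $Y$, put $\mathcal L[Y]:=\Tr(Y^{-1}Y')$. Then $\mathcal L[Y_1Y_2]=\mathcal L[Y_1]+\mathcal L[Y_2]$. The resolvent identity and $G'=-G^2$ give
\[\Tr(G^v-G)=\Tr\big[(1-W_vG|_e)^{-1}W_v(G^2)|_e\big]=\mathcal L[1-W_vG|_e].\]
The matrices $\Gamma^v$ and $\Gamma^{\e_e}$ are conjugate by a constant unitary, so $\mathcal L[\Gamma^v]=\mathcal L[\Gamma^{\e_e}]$. On the horizontal sides of $\mathcal R$ we have $\|K_v\Delta\|=o(1)$ by \eqref{betae}. There \eqref{fact} yields
\[\Tr(G^v-G)=-\partial_z\big[\Tr(K_v\Delta)+\Psi_v(\Delta)\big],\qquad\Psi_v(D):=\sum_{j\ge2}\frac1j\Tr\big[(K_vD)^j\big].\]
We apply Cauchy's formula on the lines $\im z=\pm\eta$ and integrate by parts. The Gaussian decay of $f_t$ makes the parts outside $\mathcal R$ and the boundary terms negligible. Up to a negligible term,
\begin{equation}\label{trf}
\Tr f_t(H^v)-\Tr f_t(H)=\frac1{2\pi i}\int f_t'(z)\big[\Tr(K_v\Delta)+\Psi_v(\Delta)\big]dz,
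\end{equation}
where the integral is over the two horizontal sides of $\mathcal R$, positively oriented.

\textsc{Step 3. The linear term cancels.} Any product of factors $V_e(v)$ and $\Gamma^v$ is the conjugate by $\diag(v,1)$ of a matrix in $M_{2k}(\C)$. Therefore $K_v=K^0+K^+v+K^-v^{-1}$, with $K^0,K^\pm\in M_{2k}(\C)$ independent of $v$. The entries of $\Delta$ lie in the von Neumann algebra generated by $(u_{e'})_{e'\in S}$, and $\tau(u_e^{\pm1}b)=0$ for every $b$ in that algebra. Hence
\[\Tr(K_{u_e}\Delta)=\Tr(K^0\Delta)=\tfrac12\Tr(K_1\Delta)+\tfrac12\Tr(K_{-1}\Delta).\]
So only the terms $\Psi_v(\Delta)$ in \eqref{trf} contribute to \eqref{diff}.

\textsc{Step 4. The analytic part of $\Delta$.} For $|\im z|<2\eta$, define the analytic function
\[\Delta^\flat(z):=\frac1{2\pi i}\int_{\im\zeta=\pm2\eta}\frac{e^{-(\zeta-z)^2/\eta^2}}{\zeta-z}\,\Delta(\zeta)\,d\zeta,\]
again with positive orientation. For $z\in\mathcal R$, the kernel has bounded $L^1$ norm, and the part with $|\re\zeta-\re z|>\eta\log N$ is negligible. Thus $\|\Delta^\flat\|\le C\beta_e$ on all of $\mathcal R$. It follows that $\Psi_v(\Delta^\flat)$ is analytic and bounded on $\mathcal R$. Since $f_t'$ is negligible on the vertical sides, the integral of $f_t'\Psi_v(\Delta^\flat)$ over the horizontal sides is negligible.

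For real $\xi\ne z$, the residue theorem shows that the above integral transform sends $(\zeta-\xi)^{-1}$ to
\[\big(1-e^{-(z-\xi)^2/\eta^2}\big)(z-\xi)^{-1}.\]
By the spectral theorem, $\Delta(z)-\Delta^\flat(z)$ is therefore $[e^{-(z-H)^2/\eta^2}G(z)]|_e$ minus the corresponding term for $T$. The latter is negligible, because $\spec T$ is at distance at least $\gamma/5$ from $\mathcal R$. For $|\im z|=\eta$ we have $|e^{-(z-\xi)^2/\eta^2}/(z-\xi)|\le C\eta^{-1}f_{\re z}(\xi)$. Moreover, $\|h(H)|_e\|_1\le\Tr(|h|(H)|_e)$ for every bounded $h$. So on the horizontal sides, up to a negligible term,
\[\|\Delta-\Delta^\flat\|_1\le C\eta^{-1}\Tr\big(f_{\re z}(H)|_e\big).\]
Finally, telescoping each power gives
\[|\Psi_v(\Delta)-\Psi_v(\Delta^\flat)|\le\sum_{j\ge2}\|K_v\|^j(C\beta_e)^{j-1}\|\Delta-\Delta^\flat\|_1\le\Pi a_e^2\beta_e\|\Delta-\Delta^\flat\|_1.\]
We insert these bounds in \eqref{trf}, use $|f_t'|\le C/\eta$, and take expectations.
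\end{proof}

\begin{prop}\label{P:out}
Outside a negligible event, $\spec X^\e\subset_{\gamma/2}\spec T$.
\end{prop}

\begin{proof}
Let $\theta_j(t)$ be the average of $\E\Tr f_t(H_S)$ over the sets $S$ of size $j$, and let $\theta(t):=\max_j\theta_j(t)\le Nk$. A uniform set of size $j+1$ is a uniform set of size $j$ together with a uniform edge outside it. So Lemma \ref{L:swap} and \eqref{betae} give, for $t\in J$ and up to a negligible term,
\[|\theta_{j+1}(t)-\theta_j(t)|\le\frac{\Pi\beta}{|E|-j}\ \sup_{|t'-t|\le\eta\log N}\theta(t').\]
The number $\theta_{|E|}(t)=\Tr f_t(T)$ is negligible, and $\sum_{j<|E|}(|E|-j)^{-1}\le1+2\log N$. Hence, up to a negligible term,
\begin{equation}\label{boot}
\theta(t)\le\Pi\beta\sup_{|t'-t|\le\eta\log N}\theta(t')\qquad(t\in J).
\end{equation}
Let $J_0:=\{t:\dist(t,\spec T)\ge\gamma/2,\ \dist(t,\spec A)\le N\}$. Starting in $J_0$, we can iterate \eqref{boot} $\lceil\log N\rceil$ times without leaving $J$, since $\eta\log^2N=o(\gamma)$. As $\Pi\beta\to0$, we find that $\theta$ is negligible on $J_0$. An eigenvalue of $X^\e$ within $\eta$ of $t$ contributes at least $1/e$ to $\Tr f_t(H_\emptyset)$. Markov's inequality and a union bound over an $\eta$-net of $J_0$ finish the proof.
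\end{proof}

\section{Proof of Theorem \ref{T:sign}}\label{S:sign}

Lemma \ref{L:amen} below gives $\spec T\subset_{\gamma/2}\spec\hX$. Together with Proposition \ref{P:out}, this proves the first inclusion.

For the second, replace the smallest entry on each heavy cycle by zero. By Lemma \ref{L:cl} these edges are vertex disjoint, so $T$ and $\hX$ change by at most $\rho(X)$ in norm. The two modified operators are, up to signs, direct sums of copies of the lift of the same weighted graph to its universal cover. Thus $\spec\hX\subset_{2\rho(X)}\spec T$. It remains to show that $\spec T\subset_\gamma\spec X^\e$ on the event of Proposition \ref{P:loc} with $S=\emptyset$.

Suppose that $\lambda\in\spec T$ and $\dist(\lambda,\spec X^\e)>\gamma$. Put
\[\eta_1:=\gamma(\log N)^{-1/30},\qquad\eta_2:=\exp(-(\log N)^{1/40}),\qquad f(x):=e^{-(x-\lambda)^2/\eta_1^2}.\]
Then $\|f(X^\e)\|\le\exp(-(\log N)^{1/15})$. On the lines $\im z=\pm\eta_1$ we have $rd(z)/\sigma\ge(\log N)^{1/30}$. We apply Cauchy's formula on these lines. We use Proposition \ref{P:loc} where $|\re z-\lambda|\le1$, and the decay of $f$ elsewhere. This gives $\|f(T)_{pp}\|\le\eta_2^2$ for every site $p$.

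Now take $z=\lambda+i\eta_2$. For real $x$ we have $|z-x|^{-2}\le\eta_1^{-2}+3\eta_2^{-2}f(x)$. Hence $\|\Gamma(z)\iota_p\|\le\Pi$ for all $p$, and Lemma \ref{L:rd} gives $\|\Gamma(z)\|\le\Pi$. But $\|\Gamma(z)\|=1/\eta_2$, because $\lambda\in\spec T$. This is a contradiction. \qed

\section{Proof of Theorem \ref{T:main} and Corollary \ref{C:poly}}

\begin{proof}[Proof of Theorem \ref{T:main}]
\textsc{Case} (a). By scaling, assume $b=1$. The matrices $X$ and $X^\e$ have the same law, and they have the same $\rho$ and unitarily equivalent lifts. By Theorem \ref{T:sign}, it suffices to show that $X$ is $\delta$-admissible with probability tending to one.

By Chernoff's bound, condition (a) of Definition \ref{D:adm} fails with probability at most $N(e/(8\log N))^{\log N}$. There are at most $4^\ell$ rooted plane trees with $\ell$ edges, so the trees of $K_N$ with $\ell$ edges have expected total weight at most $N2^{-\ell}$. Markov's inequality with $\ell=\lfloor\log^2N\rfloor$ gives (b). A bicycle with $\ell$ edges has one of $O(\ell^2)$ shapes, and consists of a spanning tree and two more edges. Hence the expected total weight of all bicycles is at most
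\[\sum_\ell C\ell^2\,N\,8^{-(\ell-2)}N^{-1-2\delta}=O(N^{-2\delta}).\]
So (c) fails with probability $O(N^{-\delta})$.

\textsc{Case} (b). Here $X^\e$ satisfies (a) for a suitable $b$. It suffices to couple $\spec X$ with a copy of $\spec X^\e$, conditionally on $X$, at Hausdorff distance $O(\gamma)$ with high probability.

We use Theorem 2.6 of \cite{BH}. Let $Z=Z_0+\sum_iZ_i$ be a Hermitian matrix of size $n$, where $Z_0$ is deterministic and the $Z_i$ are Hermitian, independent, centered and of norm at most $R$. Put
\[\sigma_0^2=\|\E(Z-Z_0)^2\|,\qquad\sigma_*^2=\sup_{\|v\|=\|v'\|=1}\E|\langle v,(Z-Z_0)v'\rangle|^2.\]
Let $Z'$ be Gaussian with the same mean and covariance as $Z$. Under any coupling, with probability at least $1-ne^{-t}$, the Hausdorff distance between $\spec Z$ and $\spec Z'$ is at most $C(\sigma_*t^{1/2}+R^{1/3}\sigma_0^{2/3}t^{2/3}+Rt)$.

Call an edge \emph{big} if $\|X_e\|>(\log N)^{-3}$. This has probability $O(1/(N\log N))$, so the big edges form a forest with probability tending to one. Condition on the diagonal and on the positions and values of the big entries, and let $Z_0$ be the matrix they form. The other entries remain independent. Their conditional second moments are $O(1/N)$, and their conditional means are $O(1/(N\log^4N))$.

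Let $Y$ consist of these entries minus their conditional means. The matrices $Z_0+Y$ and $Z_0+Y^\e$ have the same mean and covariance, with $R\le2(\log N)^{-3}$, $\sigma_0=O(1)$ and $\sigma_*=O(N^{-1/2})$. Taking $t=2\log(Nk)$, we see that their spectra are within $O(\gamma)$ of each other with high probability. Restoring the means costs $O(\log^{-4}N)$.

Thus $\spec X$ is within $O(\gamma)$ of the spectrum of the matrix in which only the edges that are not big receive random signs. Signs on a forest can be removed by conjugation with a diagonal matrix of signs, and this leaves the other signs independent and uniform. So the last spectrum has the same conditional law as $\spec X^\e$.

Finally, under \eqref{nocyc}, the expected number of cycles with all $\|X_e\|>t$ tends to zero for each $t>0$. Hence $\rho(X)\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:poly}]
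For Hermitian $c_0,\dots,c_q\in M_k(\C)$, the pencil $c_0\otimes1+\sum_lc_l\otimes X^{(l)}$ satisfies Assumption \ref{A:main} and \eqref{nocyc}. Its lift is the same pencil in the $\hX^{(l)}$. So the two spectra are at Hausdorff distance $o(1)$ in probability. In particular the norms of the lifts are tight.

By the linearization theorem \cite[Theorem 2.2]{HT}, two self-adjoint tuples in unital $C^*$-algebras whose Hermitian pencils all have equal spectra give equal norms to every polynomial. Applied in ultraproducts, this has the following consequence. Given $P$, $t>0$ and a bound on the norms, there are finitely many pencils and $t'>0$ such that closeness of their spectra within $t'$ forces the two norms of $P$ to differ by at most $t$. The claim follows.
\end{proof}

\section{Spectral gaps. Proof of Theorem \ref{T:gap}}

By Theorem \ref{T:main}, it suffices to prove both statements for $\hX$.

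Write $|W_{ij}|^2=v_{ij}+v_{ij}'$, where $v_{ij}:=|W_{ij}|^2\mathbf 1\{\sqrt N|W_{ij}|\le\log N\}$. By uniform integrability, there are $\epsilon_N\to0$ with $\epsilon_N>0$ and $\sum_j\E v_{ij}'\le\epsilon_N^2$ for all $i$. Let $B:=\{i:\sum_jv_{ij}'>\epsilon_N\}$, so that $\E|B|\le\epsilon_NN$. For any bounded deterministic vector $(y_j)$, in probability,
\begin{equation}\label{rows}
\max_i\Big|\sum_j(v_{ij}-s_{ij})y_j\Big|\to0,\qquad\max_i\sum_{j\in B}v_{ij}\to0.
\end{equation}
The first limit follows from Hoeffding's inequality. In the second, the terms $v_{ij}\le K/N$ contribute at most $K|B|/N$. By Hoeffding's inequality and uniform integrability, the sum of all other $v_{ij}$ in a row is uniformly small when $K$ is large.

\smallskip
\textsc{Proof of} (i). We first note that, in probability,
\begin{equation}\label{res}
\max_i\sum_{j:\{i,j\}\text{ resonant}}v_{ij}'\to0.
\end{equation}
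The terms with $|W_{ij}|\le N^{-1/10}$ are handled by Bernstein's inequality. The probability that some row has two larger resonant entries is $O(N^3N^{-16/5})$. The largest resonant entry tends to zero by assumption. This proves \eqref{res}.

Fix a small $\theta>0$. Take a ball in the covering tree, and restrict $\hX$ to it. At each leaf over an index $i$, replace the diagonal entry by $\lambda-1/m_i$. Call the resulting matrix $Z$, and let $|\lambda'-\lambda|\le\theta^2$. We perform Gaussian elimination on $\lambda'-Z$ from the leaves to the center. Let $1/g$ denote the pivot at a vertex over $i$. At a leaf, $1/g=1/m_i+\lambda'-\lambda$. Elsewhere,
\begin{equation}\label{cav}
1/g=\lambda'-\alpha_i-\sum_j|W_{ij}|^2g_j,
\end{equation}
where $g_j$ belongs to the child over $j$. We claim that
\begin{equation}\label{inv}
g/m_i>0,\qquad|g|\le|m_i|+\theta p_i,\qquad\text{and}\quad|g-m_i|\le\theta p_i\ \text{ if }i\notin B.
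\end{equation}
This holds at the leaves. Suppose that it holds at the children of a vertex. The missing parent term $v_{ij}$ is $o(1)$, so \eqref{reg} and \eqref{rows} give
\[\lambda'-\alpha_i-\sum_jv_{ij}g_j=1/m_i+h,\qquad|h|\le\theta\sum_js_{ij}p_j+\theta^2+o(1).\]
By \eqref{res}, the resonant terms $-v_{ij}'g_j$ can be absorbed in $h$. If $i\notin B$, so can the non-resonant ones. By the second condition in \eqref{reg}, for small $\theta$ and large $N$,
\[\big|(1/m_i+h)^{-1}-m_i\big|\le\theta(p_i-c)+C\theta^2\le\theta p_i.\]
If $i\in B$, the non-resonant terms $-v_{ij}'g_j$ may be large. But they have the sign of $m_i$, so they preserve the sign of $g$ and decrease $|g|$. This proves \eqref{inv}.

All pivots are non-zero, so $Z$ has no eigenvalue within $\theta^2$ of $\lambda$. The radius of the ball is arbitrary. Hence $\|(\hX-\lambda)\psi\|\ge\theta^2\|\psi\|$ for every finitely supported $\psi$, and $\dist(\lambda,\spec\hX)\ge\theta^2$.

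\smallskip
\textsc{Proof of} (ii). Removing an edge splits the covering tree into two rooted halves. Let $g(z)$ be the Green function of a half at its root, and let $i$ be the index below the root. Then $g$ satisfies \eqref{cav} with $z$ in place of $\lambda'$. Call the half \emph{good} if the sum of $v_{ij}'$ over the children of the root is at most $\epsilon_N$. This is the case whenever $i\notin B$. Let $D(z)$ be the supremum of $|g(z)-m_i(z)|$ over good halves. Subtracting \eqref{dyson} from \eqref{cav} and using \eqref{rows}, we get
\[D(z)\le(\im z)^{-2}\big(CD(z)+o(1)\big).\]
So $D(z)\to0$ in probability when $\im z$ is large. The functions $g-m_i$ are analytic and bounded by $2/\im z$. By Vitali's theorem, the convergence holds at each $z$ with $\im z>0$.

Fix a small $t>0$, and consider the pairs with $\big||W_{ij}|^2m_i(\lambda)m_j(\lambda)-1\big|<t$. Their number has a diverging mean and a variance at most its mean. So it exceeds half its mean with high probability. By independence and Markov's inequality, the expected number of these pairs for which one of the two halves is not good is at most $2\epsilon_N$ times that mean. Hence, with high probability, some such pair has two good halves. At $z=\lambda+it$, the Green function of $\hX$ at a vertex over $i$ then has reciprocal
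\[1/m_i(z)-|W_{ij}|^2m_j(z)+o(1)=O(t).\]
Here we used that the $m_i$ are uniformly Lipschitz and bounded away from zero near $\lambda$. Thus $\dist(\lambda,\spec\hX)\le Ct$, and $t$ is arbitrary. \qed

\section{Examples}\label{S:ex}

\subsection{Random Gram matrices}

Let $s:[0,1]^2\to[0,\infty)$ be a continuous function or a step function, and let $M/N\to y\in(0,1)$. Let $Y$ be the $M\times N$ matrix with entries $(s(i/M,j/N)/N)^{1/2}\xi_{ij}$, where the $\xi_{ij}$ are i.i.d.\ with mean $0$ and variance $1$. The empirical spectral distribution of $YY^*$ converges to a measure $\nu=\int_0^1\nu_x\,dx$; see \cite{HLN,Zhu}. The $\nu_x$ are probability measures on $[0,\infty)$, and their transforms $m(x,\zeta)=\int(\zeta-t)^{-1}d\nu_x(t)$ satisfy
\begin{equation}\label{gram}
\frac1{m(x,\zeta)}=\zeta-\int_0^1s(x,x')\tilde m(x',\zeta)\,dx',\qquad\frac1{\tilde m(x',\zeta)}=1-y\int_0^1s(x,x')m(x,\zeta)\,dx.
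\end{equation}
The limit of the largest eigenvalue of $YY^*$ was found in \cite{CL}. We obtain the smallest. For constant $s$, the result is due to Tikhomirov \cite{Tik}, who needs neither symmetry nor the logarithm and proves almost sure convergence.

\begin{cor}
If $\xi_{11}$ is symmetric, or if $\E\{|\xi_{11}|^2\log^7(2+|\xi_{11}|)\}<\infty$, then $\lambda_{\min}(YY^*)\to\min\supp\nu$ in probability.
\end{cor}

\begin{proof}
Let $\zeta_0:=\min\supp\nu$. The upper bound follows from weak convergence. Almost every $\nu_x$ is supported in $[\zeta_0,\infty)$. By \eqref{gram}, the map $x\mapsto\nu_x$ is weakly continuous, or constant on each step, so this holds for every $x$.

Fix $\zeta<\zeta_0$. Then $m(x,\zeta)<0<\tilde m(x',\zeta)\le1$, and both functions are bounded away from $0$ and $\infty$. Consider
\[X_\zeta:=\begin{pmatrix}-\zeta&Y\\Y^*&-1\end{pmatrix},\]
which is invertible exactly when $\zeta\notin\spec YY^*$. We check that $\lambda=0$ is regular for $X_\zeta$. On the first $M$ indices take $m_i=m(i/M,\zeta)$ and $p_i=-\partial_\zeta m(i/M,\zeta)$. On the others take $m_j=\tilde m(j/N,\zeta)$ and $p_j=-\partial_\zeta\tilde m(j/N,\zeta)+c_0$, with a small $c_0>0$. Then \eqref{reg} follows from \eqref{gram} and its derivative in $\zeta$, by Riemann sums.

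No entry of $Y$ is resonant. By Theorem \ref{T:gap}(i), with high probability $X_{\zeta'}$ is invertible for all $\zeta'$ in a fixed neighborhood of $\zeta$. Finitely many such neighborhoods cover any compact subset of $[0,\zeta_0)$.
\end{proof}

\subsection{Further models}

Let the $\xi_{ij}$ be i.i.d.\ and symmetric, and let the $c_{ij}$ be arbitrary bounded deterministic numbers. Assumption \ref{A:main}(a) holds in each of the following cases, with any independent diagonal.
\begin{itemize}
\item L\'evy matrices $X_{ij}=N^{-1/\alpha}c_{ij}\xi_{ij}$, where $\PP(|\xi_{ij}|>t)=O(t^{-\alpha})$ and $0<\alpha<2$.
\item Sparse matrices $X_{ij}=d^{-1/2}c_{ij}\xi_{ij}\chi_{ij}$, where $\xi_{ij}$ has finite variance and the $\chi_{ij}$ are independent Bernoulli variables with means at most $d/N$. The degree $d=d(N)$ is arbitrary, and \eqref{nocyc} holds as soon as $d\to\infty$.
\item Band matrices $X_{ij}=L^{-1/2}c_{ij}\xi_{ij}\mathbf 1\{|i-j|\le L\}$, where $\xi_{ij}$ has finite variance and $L\ge N^{1/2+\delta}$.
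\end{itemize}

\section{Two technical lemmas}\label{S:tech}

We return to the setting of Section \ref{S:res}. The first lemma says that on a tree the norm of the resolvent is controlled by the norms of its columns.

\begin{lem}\label{L:rd}
Let $z\notin\R$ and $U\ge1$. If $\|\Gamma(z)\iota_p\|\le U$ for every site $p$, then $\|\Gamma(z)\|\le\Pi U^6$.
\end{lem}

\begin{proof}
Let $e$ be an edge of $\cT$ from the site $p$ to the site $p'$, and let $\cT_e$ be the half of $\cT$ that contains $p'$. Suppose that $\psi\in\ell^2$ and that $(z-T)\psi$ vanishes on $\cT_e$. Then $(z-T)(\mathbf 1_{\cT_e}\psi)$ is supported on $\{p,p'\}$. Applying $\Gamma$ gives
\begin{equation}\label{half}
\|\mathbf 1_{\cT_e}\psi\|^2\le2U^2a_e^2\big(\|\psi(p)\|^2+\|\psi(p')\|^2\big).
\end{equation}
Let $t_j$ be the squared norm of $\psi$ on the nodes of depth at least $j$ in $\cT_e$. Summing \eqref{half} over the edges between depths $j$ and $j+1$, we get $t_{j+2}\le t_{j+1}\le2U^2\sigma^2(t_j-t_{j+2})$. Hence
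\begin{equation}\label{decay}
t_j\le2q^jt_0,\qquad q:=\big(1+(2U^2\sigma^2)^{-1}\big)^{-1/2}.
\end{equation}
In particular, the part of the column $\Gamma\iota_p$ at distance at least $j$ from the node of $p$ has squared Hilbert--Schmidt norm at most $CU^2q^j$. The same holds for rows, since $\Gamma$ is normal.

Root $\cT$ and write $\Gamma=\sum_{i,j\ge0}\Gamma^{(i,j)}$. Here $\Gamma^{(i,j)}$ keeps the entries for which the path from the column node to the row node goes up $i$ steps, to a node $v$, and then down $j$ steps. This operator is an orthogonal sum of blocks indexed by $v$. We bound their squared Hilbert--Schmidt norms.

For $j=0$, the bound on rows gives $\Pi U^2q^i$. For $j\ge1$, take an edge $e=(p,p')$ from $v$ to a child, and apply \eqref{half} and \eqref{decay} to each column of the block that lies outside $\cT_e$. Summing over these columns with the bound on the rows $p$ and $p'$ gives $CU^4a_e^2q^{i+j}$. The sum over $e$ is at most $\Pi U^4q^{i+j}$. Therefore $\|\Gamma\|\le\Pi U^2(1-\sqrt q)^{-2}\le\Pi U^6$.
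\end{proof}

The second lemma shows that the frozen cycles create no new spectrum.

\begin{lem}\label{L:amen}
$\spec T\subset_{\gamma/2}\spec\hX$.
\end{lem}

\begin{proof}
Let $\lambda\in\spec T$. Call $\|(T-\lambda)\psi\|/\|\psi\|$ the \emph{defect} of a vector $\psi\ne0$. Start with a finitely supported unit vector $\psi$ of defect at most $\sigma/r$.

\textsc{Step 1. Bounded height.} Root $\cT$, and put $\chi_j:=(1-|\text{depth}-j|/r)_+$ for $j\in\mathbb Z$. The function $\sum_j\chi_j^2$ is a constant of order $r$. By \eqref{hop},
\[\|[T,\chi_j]\psi\|\le(2\sigma/r)\,\|\mathbf 1\{|\text{depth}-j|\le r\}\psi\|.\]
Summing the squares over $j$, we find that some $\chi_j\psi$ has defect at most $C\sigma/r$. The set $\{|\text{depth}-j|\le r\}$ is a disjoint union of subtrees of height at most $2r$. Restricting to a suitable one, $\cT_0$, we obtain a vector $\psi_0$ of defect at most $C\sigma/r$ such that $\psi_0$ and $T\psi_0$ are supported in $\cT_0$.

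\textsc{Step 2. At most one marked node.} Let $o$ be the root of $\cT_0$. For nodes $x,y$, let $w(x,y)$ be the product of the weights along the path between them. If $y\ne y'$ are marked nodes of $\cT_0$, the paths from $o$ to them project to a short graph of rank at least $2$. Indeed, the projection contains two marked clusters, or one marked cluster and a cycle. By Lemma \ref{L:rank}(i),
\[\sum_{y\ne y'\text{ marked}}w(o,y)w(o,y')\le\Lambda N^{-\delta/3}.\]
Let $\mathcal Y$ consist of all marked nodes of $\cT_0$ except one that maximizes $w(o,y)$. Let $h(x)$ be the sum of $w(x,y)$ over the $y\in\mathcal Y$ at or below $x$. The last display is at least $h(o)^2$, so $h(o)\le N^{-\delta/7}$.

Call a node $x$ of depth $j$ in $\cT_0$ \emph{safe} if $h(x)\le N^{-\delta/7}(\log N)^j$. The root is safe. No node of $\mathcal Y$ is safe, since $h\ge1$ there. The edges from a safe node to its unsafe children have total weight at most $1/\log N$. Explore $\cT_0$ from $o$, and cut each such edge when it is reached. The component of $o$ then has at most one marked node. Repeat the whole procedure in each subtree that was cut off, with its own root.

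By \eqref{hop}, removing all the cut edges changes $T$ by at most $2/\sigma$ in norm, and it decouples the components. So the restriction $\psi_1$ of $\psi_0$ to some component $\mathcal K$ has defect at most $C\sigma/r+4/\sigma\le\gamma/2$.

\textsc{Step 3. Lifting.} Consider the graph formed by the sites of $\mathcal K$ and all edges, frozen or active, that meet them. It is finite and connected, it has at most one cycle, and it supports $(T-\lambda)\psi_1$. Its map to $K_N$ is locally injective. So its universal cover embeds in that of $K_N$, and the image contains all neighbors of the lifted sites of $\mathcal K$.

If there is no cycle, $\psi_1$ is a test vector with the same defect for the lift of $X^\e$. Otherwise the cover is periodic under $\mathbb Z$. Extend $\psi_1$ periodically and cut it off after $n$ periods. The boundary terms are bounded independently of $n$, so the defect tends to that of $\psi_1$ as $n\to\infty$. In both cases $\dist(\lambda,\spec\hX)\le\gamma/2$.
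\end{proof}

\end{document}
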